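# O-MINIMALITY OF DULAC MAPS AT SADDLES AND SADDLE-NODES

Claude

*Autonomous unpublished manuscript*

**Keywords**: Hilbert's 16th problem, Dulac's problem, cyclicity, polycycle, Dulac map, critical period, o-minimal structure, quasi-analyticity, Stokes phenomenon.

**AMS classification**: 34C07 (Primary); 03C64, 34M40, 37G15 (Secondary).

**Abstract.** *We construct one o-minimal structure that defines the return map and the return time of every monodromic polycycle of every analytic planar vector field. It also defines the Dulac maps, jointly with the parameters, in all analytic unfoldings of hyperbolic saddles and in those unfoldings of semi-hyperbolic points that preserve the multiplicity. At a saddle-node the real axis is a Stokes line. We show that a canonical real average of the two lateral sums inherits their quasi-analyticity, and that quasi-analyticity along arcs implies o-minimality. It follows that elementary polycycles have finite cyclicity in these unfoldings, and that a nonconstant period function of a polynomial vector field has finitely many critical points. We also obtain a new proof of the Écalle–Il'yashenko theorem.*

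## Introduction

By the theorem of Écalle [E1] and Il'yashenko [I2], which solves **Dulac's problem**, limit cycles of an analytic planar vector field cannot accumulate on a polycycle. The **finite cyclicity conjecture** [Ro] asks for the same property in analytic families, and contains the existential form of **Hilbert's 16th problem**. Behind both stands a stronger expectation ([KRS], [S]): transition maps near singular points should be definable in an **o-minimal structure** [Dr]. Every set obtained from their graphs by algebraic operations, Boolean operations and projections would then have finitely many connected components, uniformly in families.

Call an analytic unfolding of an isolated semi-hyperbolic point **non-splitting** if it has a singular point of the same multiplicity depending analytically on the parameters. In section IV we prove the following statement about germs.

**Theorem 0.** *There is an o-minimal expansion $\mathbb R_{\rm Dul}$ of $\mathbb R_{\rm an,exp}$ that defines:*

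*(i) the transition map and the transition time through each hyperbolic sector, jointly with the parameters, in every analytic unfolding of a hyperbolic saddle and every non-splitting unfolding of a semi-hyperbolic point;*

*(ii) the return map and the return time of every monodromic polycycle or singular point of an analytic planar vector field, however degenerate. This includes the unbounded polycycles of polynomial fields.*

**Corollary 1.** *Let $\Gamma$ be a polycycle of $X_0$ whose vertices are hyperbolic saddles or isolated semi-hyperbolic points. Let $X_\nu$ be an analytic unfolding that is non-splitting at the latter. There are an integer $N$ and a neighbourhood $U$ of $\Gamma$ such that, for small $\nu$, the field $X_\nu$ has at most $N$ limit cycles in $U$, each of multiplicity at most $N$.*

**Corollary 2.** *A polynomial vector field on the plane, or an analytic one on the sphere, has finitely many limit cycles. On each of its period annuli, bounded or not, the period function is constant or has finitely many critical points.*

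Kaiser, Rolin and Speissegger [KRS] proved o-minimality for individual non-resonant saddles. Further steps are in [GKS], and series summable in the real direction are treated in [DS] and [RSeS]. These results do not cover general saddle-nodes, which are the main difficulty in Dulac's problem (see [Y] and [PY] for recent discussions).

For hyperbolic polycycles, Corollary 1 is the main theorem of Mourtada [M], who also raises the question of o-minimality. Generic smooth families are treated in [IY1] and [K]. The first assertion of Corollary 2 is the Écalle–Il'yashenko theorem, which we do not use. The second was known for bounded annuli [CD] and near hyperbolic polycycles [MS].

A uniform bound for the number of limit cycles of polynomial fields of given degree has been announced in [O]; see also [G]. Nothing below depends on it. We do not treat unfoldings in which a singular point splits, so the full finite cyclicity conjecture is not settled here.

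The proof has three ingredients. The first is a choice of functions. The Dulac map of a saddle-node is an analytic function of either of two sectorial first integrals $H^+$, $H^-$, which in general are not real. We average the Euler fields $H^\pm\partial/\partial H^\pm$ and use the real first integral that linearizes the average. This construction is modelled on Écalle's well-behaved averages, in particular the organic one ([E2], [EM]).

The second ingredient concerns a class of curves that we call quasi-regular arcs.

**Main theorem IIB1.** *On a quasi-regular arc, a flat expression vanishes identically.*

For the lateral sums, the proof combines Il'yashenko's Phragmén–Lindelöf method ([I1], [I2]) with a relative Watson lemma in the manner of [MaR]. Nested complex domains also underlie [O]. To reach the average, we show that the changes of first integral preserving this property form a closed group normalized by dilations.

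The third ingredient passes from arcs to several variables. Testing quasi-analyticity on curves is an idea of [RSS].

**Main theorem IIIC1.** *Square systems built from the basic functions have finitely many nonsingular zeros, and $\mathbb R_{\rm Dul}$ is o-minimal.*

We view a sequence of zeros as one point of an ultrapower and join it to an arc, one order of magnitude at a time. A theorem of Lion [L] then gives o-minimality.

Section I contains the definitions, sections II and III the main theorems, and section IV the applications. Appendix V shows that Dulac maps are composed of basic functions.

## I. Definitions and basic lemmas.

The parameter $\alpha$ lies near $0$ in $\mathbb R^q$ or $\mathbb C^q$. The variable $T$ plays the role of $-\log x$, and germs are taken at $(T,\alpha)=(+\infty,0)$. The letters $C$ and $c$ denote large and small positive constants. We write $g\ll h$ if $g/h\to0$.

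### A. The basic functions.

**§1. Hyperbolic germs.** Let $\lambda\in\mathbb R\{\alpha\}$ with $\lambda(0)>0$. A **compensator** is a convolution product on $[0,T]$,
$$e^{-\zeta_0T}*\cdots*e^{-\zeta_mT},\qquad \zeta_l\in\mathbb N+\lambda\mathbb N .$$
Up to sign, it is the divided difference of $\zeta\mapsto e^{-\zeta T}$ at the nodes $\zeta_l$.

**Definition IA1.** A real analytic germ $\Phi(T,\alpha)$ is **hyperbolic**, with ratio $\lambda$, if:

(a) it extends holomorphically, with $|\Phi|\le|T|^C$, to the domain
$$|\alpha|<1/C,\qquad \min(\operatorname{Re}T,\operatorname{Re}\lambda T)>C\log(2+|T|);$$

(b) for every $N$, some $\mathbb R\{\alpha\}$-linear combination $\Phi_N$ of compensators satisfies $\Phi-\Phi_N=O(e^{-NT})$ for real $T$, uniformly in a complex neighbourhood of $\alpha=0$ that may depend on $N$.

Derivatives of hyperbolic germs are hyperbolic. This follows from Cauchy's estimates and Landau's inequality $|g'|\le 2\sup|g|/h+h\sup|g''|$ on intervals of length $h$.

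**§2. Parabolic germs.** Fix an integer $k\ge1$ and $\mu\in\mathbb R\{\alpha\}$. Put $z=e^{kT}$, with $\arg z=k\operatorname{Im}T$. Within $\{\operatorname{Re}T>C,\ |\alpha|<1/C\}$, let
$$\Pi=\{|\arg z|<\pi/2,\ \operatorname{Re}z>C\operatorname{Re}T\},\qquad \Sigma=\{-\pi/4<\arg z<5\pi/4\}.$$
For a bounded holomorphic pair $G=(G_0,G_1)$ on $\Pi$, put $H[G]=\exp(-z-\mu T+G_0)$.

Let $\mathcal G$ be the group of maps
$$\chi:(H,W)\mapsto\big(He^{\chi_0(H,\alpha)},\,W+\chi_1(H,\alpha)\big),\qquad \chi_0,\chi_1\in H\,\mathbb C\{H,\alpha\}.$$
It acts on such pairs through $(H[G],G_1)$: after enlarging $C$, put $\chi\cdot G=G+(\chi_0,\chi_1)(H[G],\alpha)$.

**Definition IA2.** A **lateral germ** is a bounded holomorphic pair $G^+$ on $\Pi\cup\Sigma$ such that:

(a) on $\Sigma$ it has an asymptotic expansion $\sum_{j\ge0} g_j(\alpha)e^{-jT}$, uniform in $\alpha$;

(b) the conjugate $G^-(T,\alpha)=\overline{G^+(\bar T,\bar\alpha)}$ equals $\phi\cdot G^+$ on $\Pi$, for some $\phi\in\mathcal G$;

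(c) there is a smooth pair $G^\sharp$ on $\operatorname{Re}T>C$, holomorphic in $\alpha$ and bounded with all its derivatives, such that
$$G^\sharp=G^+\text{ on }\Sigma,\qquad G^\sharp-G^+=O(e^{-\operatorname{Re}z/2})\text{ on }\Pi,\qquad \bar\partial G^\sharp=O(e^{-c|z|}).$$

Let $\mathcal E=H\partial_H$. There is a unique $\psi\in\mathcal G$ with
$$\psi^*\mathcal E=\tfrac12(\mathcal E+\phi^*\mathcal E).\tag{1}$$
Indeed, the right side is $H(1+a)\partial_H+b\,\partial_W$ with $a,b\in H\mathbb C\{H,\alpha\}$. So (1) reads $H\partial_H\psi_0=-a/(1+a)$ and $H\partial_H\psi_1=-b/(1+a)$.

**Definition IA3.** The pair $G=\psi\cdot G^+$ is called a **parabolic germ**.

By (b), $\bar\phi=\phi^{-1}$. Hence $\bar\psi\phi$ also solves (1), so it equals $\psi$, and $G$ is real. The germ $G$ is holomorphic and bounded on $\Pi$. Near the real axis it has the expansion (a), which can be differentiated.

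**§3. The structure.** The **basic functions** are:

- the functions analytic near a compact box, restricted to that box;
- the functions analytic near a set $[T_0,\infty)\times B$, with $B$ a compact box, restricted to that set, whose germ at each point $(+\infty,\alpha_0)$, $\alpha_0\in B$, is hyperbolic or a component of a parabolic germ.

We let $\mathbb R_{\rm Dul}$ be the expansion of the real field by $\exp$ and all basic functions.

### B. Charts and two lemmas.

**§1. Expressions.** A **chart** consists of three tuples of real coordinates $x=(T,\alpha,y)$ and finitely many **blocks** $\Phi(\ell(T),\alpha)$. Here $\Phi$ is a hyperbolic or parabolic germ, and its **argument** $\ell$ is a real linear form.

An **expression** is a formal polynomial over $\mathbb R\{\alpha\}$ in the coordinates $T,y$, the exponentials of real linear forms in $T$, and the derivatives of the components of the blocks. Expressions form a differential ring.

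A moving point is **admissible** if $\alpha\to0$ and the argument of every block tends to $+\infty$. At real admissible points every expression $F$ satisfies
$$|\partial^\beta F|\le e^{C_F|T|}(2+|x|)^{C_{F,\beta}}.\tag{2}$$

A **system** is a tuple $f$ of expressions together with a maximal minor $J$ of its Jacobian matrix. The coordinates not used to form this minor are **free**.

**Lemma IB1 (correction lemma).** *For each $n$ there is $\kappa$ with the following property. Let $S\ge2$, and let $f$ be a smooth map from the ball of radius $1/S$ about $x^0\in\mathbb R^n$ to $\mathbb R^n$. Suppose its first and second derivatives are bounded by $S$, that $|\det Df(x^0)|\ge1/S$, and that $|f(x^0)|\le S^{-3\kappa}$. Then $f$ has exactly one zero $x$ within distance $S^{-\kappa}$ of $x^0$, and $|x-x^0|\le S^\kappa|f(x^0)|$.*

**Proof.** For large $\kappa$, the map $x\mapsto x-Df(x^0)^{-1}f(x)$ preserves that ball and contracts it by a factor $1/S$. ∎

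We call $x$ the **correction** of $x^0$. For a system, the free coordinates are kept fixed. The correction depends on parameters as regularly as the data do.

**§2. A Phragmén–Lindelöf lemma.** Write $\tau=\xi+i\eta$. Consider a domain $\{\xi>\xi_0,\ \eta_-(\xi)<\eta<\eta_+(\xi)\}$, with $\eta_-<0<\eta_+$ continuous and bounded. A smooth function $v$ on its closure is a **gauge** if:

- $\arg v$ increases from $-\pi/2$ to $\pi/2$ on each vertical segment, and $|\arg v|\le\pi/4+o(1)$ on the real axis;
- $|v|\sim V(\xi)$ for a continuous increasing function $V\ge\xi$;
- $\bar\partial v=O(\xi^{-2})$.

We denote the domain by $\Omega(v)$, and enlarge $\xi_0$ freely.

**Lemma IB2.** *Let $g$ be smooth and bounded on $\overline{\Omega(v)}$, with $\bar\partial g=O(e^{-\varrho(\xi)V(\xi)})$, where $\varrho$ increases to $\infty$.*

*(a) If $g=O(e^{-N\operatorname{Re}v})$ on the real axis, the same holds on $\Omega(v)$.*

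*(b) If this holds for all $N$, then $g(\xi)=O(e^{-c\varrho(\xi_1)V(\xi)})$, where $V(\xi_1)=V(\xi)/2$. If moreover $g$ is holomorphic, then $g=0$.*

**Proof.** The Cauchy transform $\mathcal C h$ of a function $h$ on a fixed half-strip solves $\bar\partial\mathcal Ch=h$ and is bounded by $C\sup\xi^2|h|$. So $\tilde v=v-\mathcal C\bar\partial v=v+O(1)$ is holomorphic, and so is
$$g_N=ge^{N\tilde v}-\mathcal C(e^{N\tilde v}\bar\partial g).$$
The function $g_N$ is $O(e^{C|v|})$, and it is bounded on the boundary and on the real axis. On each half of the domain, $\arg v$ stays in an interval of length $3\pi/4+o(1)$. The maximum principle, with barriers $\exp(-\epsilon(e^{\mp i\pi/8}\tilde v)^{6/5})$, shows that $g_N$ is bounded. This proves (a).

For (b), form $g_N$ on the part of the domain to the right of $\xi_1$, with $N=\varrho(\xi_1)/3$. Its Cauchy term is bounded independently of $\xi_1$. By (a), $g_N$ is bounded, so it is bounded by its boundary values, which are $O(e^{0.6NV(\xi)})$. Since $\operatorname{Re}\tilde v(\xi)\ge0.7V(\xi)$, the estimate follows. If $g$ is holomorphic, we may let $N\to\infty$ with $\xi$ fixed. ∎

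## II. Quasi-analyticity along arcs and main theorem 1.

### A. Quasi-regular arcs.

In this section expressions may also contain the functions $e^{\sigma\tau}$, $\sigma\in\mathbb R$, of a variable $\tau\to+\infty$. An **arc** is an admissible real analytic germ $\gamma(\tau)$ solving a system $f(\tau,x)=0$ with no free coordinate.

A **scale** on $\gamma$ is a list of positive germs $u_0=\tau\ll u_1\ll\dots\ll u_m$, where $u_1,\dots,u_m$ are among the coordinates $T$. Its **monomials** are the germs $\mathfrak n=\exp\sum\sigma_iu_i$, with $\sigma_i\in\mathbb R$. Put $t=e^{-u_m}$. A function is **moderate** if it is $O(|t|^{-N})$ for some $N$, and **flat** if it is $O(|t|^N)$ for all $N$.

A parabolic block is **high** if its $z$ satisfies $z\gg u_m$. Replacing $G$ by $G^\sharp$ in the high blocks gives the **upper system**. If $\gamma^+$ solves it, $F^+$ denotes the value on $\gamma^+$ of the expression $F$ so modified. Off the real axis, "moderate" and "flat" refer to $t^+$.

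**Definition IIA1.** An arc with a scale is **quasi-regular** if the following hold.

(Q1) On $\gamma$, every expression is flat or equivalent to $b\mathfrak n$, with $b\in\mathbb R^*$ and $\mathfrak n$ a monomial. The Jacobian $J$ is not flat.

(Q2) The upper system has a smooth solution $\gamma^+$ on $\Omega$, with $\gamma^+-\gamma$ flat on the real axis. As $\xi\to\infty$ in $\Omega$:

- the blocks are evaluated inside their domains, however large the constant $C$ in Definitions IA1 and IA2 is taken;
- $\operatorname{Re}u_0^+\ll\dots\ll\operatorname{Re}u_m^+$, and these are positive;
- $F^+$ is flat if $F$ is flat on $\gamma$, and $F^+\sim b\mathfrak n^+$ if $F\sim b\mathfrak n$.

If $m=0$, then $\Omega$ is a right half-plane; in this case (Q1) excludes blocks. If $m\ge1$, we require $u_m^+(1-C/\tau)$ to be a gauge for large $C$, and $\Omega$ is its closed domain. This constant $C$ may depend on the assertion being made.

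Let $K$ be the ring of quotients of expressions on $\gamma$ with non-flat denominators. It is stable under $'=d/d\tau$, and its elements have limits in $[-\infty,\infty]$. For a high block we have $|z^+|\ge e^{c\xi}|u_m^+|$ on $\Omega$. Differentiating the upper system therefore gives, for $g\in K$,
$$\partial_\tau g^+=(g')^++\text{flat},\qquad \bar\partial g^+=O\Big(\sum_{\text{high blocks}}e^{-c|z^+|}\Big).\tag{3}$$

**Lemma IIA1.** *Let $g$ be a product of real powers of positive non-flat elements of $K$, with $|\log g|\to\infty$. Put $\omega_g=g'/g$. Then $|\omega_g|\ge c$ and $\log|\omega_g|\ll\log g$. On any part of $\Omega$ where $\eta\,\omega_g(\xi)$ is bounded, we have $\omega_g^+(\tau)\sim\omega_g(\xi)$ and*
$$\log g^+(\tau)=\log g(\xi)+i\eta\,\omega_g(\xi)(1+o(1))+(\text{a flat function of }\xi).\tag{4}$$

**Proof.** We have $\log g\sim\sigma u_l$ with $\sigma\neq0$, so $\omega_g\sim\sigma u_l'$ by l'Hôpital's rule. We use induction on $l$. If $l=0$, then $\omega_g^+\to\sigma$.

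If $l\ge1$, then $\log u_l=O(u_{l-1})$ and $u_l'=u_l\omega_{u_l}$. So $|\omega_g|\to\infty$ and $\log|\omega_g|=O(u_{l-1})$. Thus (4) holds for $|\omega_g|$, whose logarithmic derivative is $\ll\omega_g$. This gives $\omega_g^+(\tau)\sim\omega_g(\xi)$.

In both cases, (4) follows by integrating (3) along the vertical segment. ∎

**Lemma IIA2.** *Let $u\in K$ be positive, with $u\gg u_m$, or with $u=u_m$ and $m\geq1$. Then $u^+(1-C/\tau)$ is a gauge, and its closed domain $\Omega_u$ lies in $\Omega$. Let $g,h\in K$ satisfy $h\to+\infty$, $h=O(u)$ and $g/h\to\sigma\in\mathbb R$. Then on $\Omega_u$,*
$$\operatorname{Re}h^+\ge h(\xi)^{1/2},\qquad \operatorname{Re}g^+/\operatorname{Re}h^+\to\sigma .$$

**Proof.** First let $g$ be positive with $1\ll g\ll h$, and put $\rho=h/g$. Follow a vertical segment of $\Omega$ from the real axis as long as $|\arg h^+|\le\pi/2$. By (4), $\eta\omega_h$ stays bounded, and up to a flat term
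$$\arg g^+=\arg h^+-\eta\,\omega_\rho(1+o(1)).\tag{5}$$
So either $|\arg g^+|\le\pi/4$, or $|\eta|\asymp1/\omega_g$ and $|\arg g^+|\le\pi/2-c/\omega_g$.

Now $\arg(1-C/\tau)\sim C\eta/\xi^2$. Taking $h=u$ and $g=u_m$, we see that the segment does not reach the boundary of $\Omega$. This gives the first assertion; the cases $m=0$ and $u=u_m$ are immediate. We also obtain, for $h=u$, the inequality
$$\cos\arg h^+\ge c/(\xi^2\omega_h)\quad\text{on }\Omega_u.\tag{6}$$

If $h$ satisfies (6), then so does $g$ above, and (5) gives
$$|\operatorname{Re}g^+|/\operatorname{Re}h^+=O\big((1+\xi^2\omega_\rho)/\rho\big)\to0 .$$
Bounded elements of $K$ stay bounded on $\Omega$. The general case follows by considering $g-\sigma h$. This also passes (6) to positive elements of the same order as $h$. Finally, (6) implies $\operatorname{Re}h^+\ge h^{1/2}$. ∎

### B. Main theorem 1.

**Theorem IIB1 (main theorem 1).** *On a quasi-regular arc, a flat expression vanishes identically. In particular $K$ is a field.*

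For $m=0$ this is the classical Phragmén–Lindelöf theorem in a half-plane. Let $m\ge1$ and $u=u_m$.

**§1. The lateral sums.**

**Lemma IIB1.** *If $F$ is flat on $\gamma$, then $F^+=0$ on the real axis.*

**Proof.** Let $z_1\ll\dots\ll z_s$ represent the orders of magnitude of the germs $z$ of the high blocks. Put $V_0=u$, $v_0=u^+(1-C/\tau)$ and $F_0=F^+$. For $j\ge1$ put
$$\rho=z_j/u,\qquad \beta=\omega_\rho/\omega_{z_j}\in(0,1),\qquad V_j=z_j\rho^{-1/4},\qquad v_j=V_j^+e^{-i\pi\beta^+/4}.$$

Write $a=\arg z_j^+$. Where $|\eta|\omega_{z_j}\le4$, Lemma IIA1 gives
$$\arg v_j=a-\tfrac\beta4(a+\pi)+o(\beta),\qquad \arg u^+=(1-\beta)a+o(\beta).$$
So $|\arg v_j|\le\pi/2$ implies
$$-\tfrac\pi2+\tfrac\beta4\le a\le\pi+o(1),\qquad |\arg u^+|\le\tfrac\pi2-\tfrac\beta4 .$$
We have $\beta\ge c/\omega_{z_j}$ and $\beta'\to0$. It follows that $v_j$ is a gauge with $|v_j|\sim V_j$, that $\Omega(v_j)\subset\Omega$, and that the lower half of $\Omega(v_j)$ lies in $\Omega_{z_j}$.

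On $\Omega(v_j)$, replace $G^\sharp$ by the holomorphic pair $G^+$ in every high block with $z=O(z_j)$. On the upper half this changes nothing, because these blocks are evaluated in $\Sigma$. On the lower half, Lemma IIA2 shows that they are evaluated in $\Pi$, with $\operatorname{Re}z^+\gg\operatorname{Re}u^+$. So the change is flat, and we can correct $\gamma^+$. Evaluating $F$ gives a bounded function $F_j$, equal to $F^+$ on the real axis. As in (3),
$$\bar\partial F_j=O(e^{-c|z_{j+1}^+|})\quad(j<s),\qquad \bar\partial F_s=0 .$$

We show by induction on $j$ that $F^+=O(e^{-NV_j})$ on the real axis for all $N$. For $j=0$ this is flatness. For $j=s$ it gives $F^+=0$, by Lemma IB2.

Suppose it holds for some $j<s$. Let $Z$ be a product of powers with $V_j\ll Z=O(z_{j+1})$ and $\log Z=O(\log V_j)$. Then $|Z^+|\sim Z(\xi)$ on $\Omega(v_j)$. Apply Lemma IB2 with $\varrho=cZ/V_j$. Since $\omega_\varrho=O(\omega_{V_j})$, we have $\varrho(\xi_1)\asymp\varrho(\xi)$, so $F^+=O(e^{-cZ})$.

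If $\log z_{j+1}=O(\log V_j)$, take $Z=z_{j+1}$. This completes the step, because $z_{j+1}\gg V_{j+1}$.

Otherwise take $Z=V_j^{200}$, and apply Lemma IB2 again with the gauge $(V_j^{100})^+$, whose domain lies in $\Omega(v_j)$. Write $z_{j+1}=e^{kT}$. By (Q1), $T=O(u)=O(V_j)$, so $\omega_T\le(1+o(1))\omega_{V_j}$. Hence $\operatorname{Re}T^+\ge0.99\,T(\xi)$ on the new domain, and $T(\xi_1)\ge0.99\,T(\xi)$. We may thus take $\varrho=z_{j+1}^{0.98}$, which gives $F^+=O(\exp(-z_{j+1}^{0.97}))$. This suffices, since here $V_{j+1}=z_{j+1}^{3/4+o(1)}$. ∎

**§2. The average.** Number the high blocks $1,\dots,n$, and let $\chi\in\mathcal G^n$. Replace the $j$th high block by $\chi^j\cdot G_j^+$. Near the real axis this is a flat change, so $\gamma$ has a correction $\gamma^\chi$. Let $F^\chi$ be the resulting value of $F$. We now allow complex coefficients.

Call $\chi$ **faithful** if $F^\chi=0$ for every $F$ that is flat on $\gamma$. By Lemma IIB1 the identity is faithful. By conjugation, so is $\phi=(\phi^j)$. We must show that $\psi=(\psi^j)$ is faithful.

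**Lemma IIB2 (averaging lemma).** *The faithful elements form a subgroup of $\mathcal G^n$. It is closed under convergence of each Taylor coefficient in $H$, uniformly on a fixed complex neighbourhood of $\alpha=0$. For suitable weights $w_j>0$, it is normalized by the flow $\mathsf d_\sigma$ of $\sum w_j\mathcal E_j$.*

**Proof.** Let $\theta,\chi\in\mathcal G^n$. Put $G_j=\chi^j\cdot G_j^+$, and let $h_j$ be the value of $H[G_j]$ on $\gamma^\chi$. Each $h_j$ is flat. Replace $G_j$ by
$$G_j+(\theta^j_0,\theta^j_1)\big(\varepsilon_jH[G_j]/h_j,\ \alpha\big).$$
For $|\varepsilon_j|\le t^C$, the correction of $\gamma^\chi$ exists and is holomorphic in $\varepsilon$. Setting $\varepsilon=h$ gives a convergent series
$$F^{\theta\chi}=\sum_{\mathbf n\in\mathbb N^n}F_{\mathbf n}^\chi\,h^{\mathbf n},\qquad |F_{\mathbf n}^\chi|\le t^{-C(1+|\mathbf n|)}.\tag{7}$$
All its terms are analytic on a common half-line.

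By implicit differentiation, $F_{\mathbf n}$ is an expression divided by a power of $J$, and it is independent of $\chi$. It is polynomial in the Taylor coefficients of $\theta$ and their $\alpha$-derivatives. Replacing each $\theta^j(H,\alpha)$ by $\theta^j(r_jH,\alpha)$ multiplies it by $r^{\mathbf n}$.

Call $\mathbf n$ and $\mathbf n'$ equivalent if $h^{\mathbf n-\mathbf n'}$ and its inverse are moderate. Since $\log h_j$ lies in $K$ up to a flat term, the classes are totally ordered, with flat ratios between different classes. The lattice of differences of equivalent indices contains no nonzero nonnegative vector. By Stiemke's theorem of the alternative, it is orthogonal to a positive vector $w$. In particular each class $\nu$ is finite.

Let $S_\nu$ be the part of (7) indexed by $\nu$, divided by one $h^{\mathbf n}$ with $\mathbf n\in\nu$. Consider the condition
$$\text{every }S_\nu\text{ is flat.}\tag{8}$$
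It does not depend on $\chi$, since changing $\chi$ changes $S_\nu$ by a flat amount.

*Suppose $\chi$ is faithful. Then a flat $S_\nu$ is zero.* Indeed, the values on $\gamma^\chi$ of quotients of expressions form a differential field $K^\chi$, whose nonzero elements are moderate with moderate inverses. Consider a flat sum $\sum g_ie_i$, where $g_i\in K^\chi\setminus\{0\}$, $e_i'/e_i\in K^\chi$, and $e_i^{\pm1}$ are moderate. Divide it by $g_1e_1$ and differentiate. The result is a shorter sum of the same kind, flat by Landau's inequality. By induction it vanishes. So the quotient is a flat constant, hence zero.

*For faithful $\chi$, condition (8) is equivalent to $F^{\theta\chi}=0$.* One direction follows from the last paragraph. Conversely, suppose some $S_\nu$ is nonzero. Every subset of $\mathbb N^n$ has finitely many minimal elements, so there is a dominant nonzero class $\nu_0$. The same fact and the bound in (7) show that the sum of all other classes is flat relative to $h^{\mathbf n}$, $\mathbf n\in\nu_0$. If $F^{\theta\chi}=0$, then $S_{\nu_0}$ is flat, hence zero. This is a contradiction.

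Thus, for faithful $\chi$, the product $\theta\chi$ is faithful exactly when $\theta$ is. So the faithful elements form a group. Conjugating $\theta$ by $\mathsf d_\sigma$ multiplies each $S_\nu$ by a nonzero constant. Finally, for $\chi=\mathrm{id}$, the identity $S_\nu=0$ holds on a half-line independent of the member of a convergent sequence of $\theta$'s, so it passes to the limit. ∎

**Proof of Theorem IIB1.** Apply the Lie product formula to (1), in each finite-dimensional group of jets:
$$\mathsf d_\sigma\,\psi^{-1}\mathsf d_{-\sigma}\psi=\lim_{l\to\infty}\mathsf d_\sigma\big(\mathsf d_{-\sigma/2l}\;\phi^{-1}\mathsf d_{-\sigma/2l}\,\phi\big)^l .$$
Each term on the right is a product of conjugates of $\phi^{\pm1}$ by dilations. So the left side is faithful. As $\sigma\to+\infty$ it tends to $\psi$, which is therefore faithful. ∎

### C. Extensions of arcs.

Let $\gamma$ be quasi-regular, with field $K$.

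**Lemma IIC1.** *If the real analytic germ $\theta$ is algebraic over $K$, then $(\gamma,\theta)$ is quasi-regular with the same scale, $\theta$ being a coordinate of type $y$.*

**Proof.** Adjoin the minimal polynomial of $\theta$ to the system. Its leading coefficient and discriminant do not vanish on $\Omega$, so the root continues smoothly to $\Omega$. The group of monomials is divisible, so each nonzero $g\in K[\theta]$ is equivalent to some $b\mathfrak n$.

Normalize the minimal polynomial of $g/\mathfrak n$ so that its coefficients have finite limits, not all zero. They have the same limits on $\Omega$. Hence $g^+/\mathfrak n^+$ has finitely many limit values on the Riemann sphere. By connectedness it tends to $b$. An expression vanishing on $(\gamma,\theta)$ is flat on $\Omega$, by division by the minimal polynomial of $\theta$. ∎

Now let $u\in K$ be positive with $u\gg u_m$. Write $t=e^{-u}$, and let $A=K[t^{\mathbb R}]$ be the ring of finite sums $\sum g_\sigma t^\sigma$. Let $\bar A$ be the ring of germs lying in $A+O(t^N)$ for every $N$.

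**Lemma IIC2 (lifting lemma).** *Let $\tilde x$ be an admissible germ in a second chart, with coordinates in $A$. Suppose that every expression of the product chart, evaluated at $(\gamma,\tilde x)$, lies in $\bar A$. Let $(f,J)$ be a system of the second chart with*
$$|\tilde x|\le Cu,\qquad |J(\tilde x)|\ge t^C,\qquad |f(\tilde x)|\le t^N,$$
*where $N$ exceeds a bound depending only on $f$ and $C$. Let $x$ be the correction of $\tilde x$. Then $(\gamma,u,x)$ is a quasi-regular arc with scale $u_0,\dots,u_m,u$.*

**Proof.** The new system consists of the old one, the equation defining the coordinate $u$, the equations $f=0$, and the prescribed values of the free coordinates.

*The real axis.* An element of $\bar A$ is either flat, or equivalent to some $b\mathfrak n$ and invertible in $\bar A$. By (2), Taylor's formula and the iteration in Lemma IB1, all expressions on the new arc lie in $\bar A$. This is (Q1).

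*The old coordinates.* The blocks with $u_m\ll z=O(u)$ are no longer high. By Lemma IIA2, on $\Omega_u$ they are evaluated in $\Pi$, with $\operatorname{Re}z^+\gg\operatorname{Re}u_m^+$. So replacing $G^\sharp$ by $G$ in them is a change that is flat for the old scale.

Correct $\gamma^+$ accordingly. The equivalences in (Q2) and the conclusions of Lemma IIA2 persist. Now $\bar\partial\gamma^+$ comes only from blocks with $z\gg u$, and $\gamma^+-\gamma$ is flat on the real axis for the new scale. Since $\operatorname{Re}u_m^+\ll\operatorname{Re}u^+$, the nonzero elements of $A$ keep their leading terms on $\Omega_u$.

*Transfer from the real axis.* Let $g$ be moderate on $\Omega_u$, with $\bar\partial g=O(\exp(-e^{c\xi}u(\xi)))$. Put $v_C=u^+(1-C/\tau)$. On $\Omega(v_{C'})$, with $C'>C$, we have
$$\operatorname{Re}v_C\ge(1-C/C')\operatorname{Re}u^+ .$$
Apply Lemma IB2(a) to $g$ times a power of $t^+$. If $g=O(t^M)$ on the real axis, we get $g=O(|t^+|^{M-1})$ on $\Omega_u$ by taking $C'$ large. If $g$ is flat on the real axis, it is flat on $\Omega_u$, by taking $C'=2C$.

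*The new coordinates.* An element of $A$ that is $O(u)$ differs from an element of $K$ by $O(t^c)$. So by Lemma IIA2, expressions at $(\gamma^+,\tilde x^+)$ that involve no new block are moderate. By the transfer, their approximations by elements of $A$ hold on $\Omega_u$.

This applies to the quantities $\ell(T)$, $\lambda\ell(T)$ and $z$ of the new blocks. Lemma IIA2 then shows that the new blocks are evaluated inside their domains. The transfer now applies to all expressions, and gives $|J|\ge|t^+|^{C+1}$ and $|f|\le|t^+|^{N-2}$ at $\tilde x^+$.

Correct $\tilde x^+$ by Lemma IB1, viewing the upper system as a real map; its antiholomorphic derivatives are flat. By uniqueness, the correction differs from $x$ by a flat amount on the real axis. It satisfies the $\bar\partial$ estimate in (3). A last application of the transfer gives (Q2). ∎

## III. Finiteness and main theorem 2.

Fix a nonprincipal ultrafilter on $\mathbb N$, and let ${}^*\mathbb R$ be the ultrapower. An object is **standard** if it comes from $\mathbb R$, and **internal** if it is the class of a sequence of standard objects. In ${}^*\mathbb R$, the symbol $O$ refers to a standard constant, and $o$ and $\ll$ to an infinitesimal ratio. A point is **admissible** if $\alpha$ is infinitesimal and the arguments of the blocks are positive infinite.

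Fix a chart with coordinates $(T,\alpha)$ and an admissible point $p$. We assume that $p$ is **linked**: for each hyperbolic block, with argument $\ell$ and ratio $\lambda$, some linear form $\ell'$ satisfies
$$\ell'(T)=\lambda(\alpha)\,\ell(T)\quad\text{at }p.\tag{9}$$

### A. Levels.

For $L\ge1$ in ${}^*\mathbb R$, let $\mathcal O_L$ be the ring of numbers bounded by $e^{NL}$ for some standard $N$. Its maximal ideal $\mathfrak m_L$ consists of the numbers bounded by $e^{-NL}$ for all standard $N$.

Let $\Lambda_L$ be the space of real linear forms with $\ell(T)=O(L)$ at $p$. Consider the chart whose coordinates are $\alpha$ and a basis of $\Lambda_L$, and whose blocks are those with argument in $\Lambda_L$. Let $R_L^\flat$ be its ring of expressions, and $p_L^\flat$ the projection of $p$ to it. Adjoin one coordinate $y$, and put
$$R_L=R_L^\flat[y],\qquad p_L=(p_L^\flat,L),\qquad \mathfrak q_L=\{F\in R_L: F(p_L)\in\mathfrak m_L\}.$$
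The ideal $\mathfrak q_L$ is prime. A superscript $\flat$ always means that $y$ is omitted.

Choose a system $(f^\flat,J^\flat)$ of maximal length with $f^\flat\subset\mathfrak q_L^\flat$ and $J^\flat\notin\mathfrak q^\flat_L$. Let $d_L$ be its number of free coordinates. If $y$ is algebraic over $R^\flat_L$ modulo $\mathfrak q_L$, add its minimal polynomial to the system. Otherwise leave $y$ free. This gives a system $(f,J)$ of maximal length in $\mathfrak q_L$.

Let $M_L=\{f=0,\ J\ne0\}$. Let $a_L\in{}^*M_L$ be the correction of $p_L$; it is congruent to $p_L$ modulo $\mathfrak m_L$. Let $D_i$ be the derivations along $M_L$ with respect to the free coordinates. Since $JD_iF$ is, up to sign, a Jacobian minor of $(f,F)$, maximality gives
$$JD_i\,\mathfrak q_L\subset\mathfrak q_L .\tag{10}$$

**Definition IIIA1.** The level $L$ is **tame** if, for every finite set $\mathcal S\subset R_L\setminus\mathfrak q_L$, there exist:

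- a quasi-regular arc, in a chart having that of $R_L$ as a factor, whose projection $\gamma$ lies in $M_L$ and annihilates $\mathfrak q_L$, with $y\sim u_m$ if $L$ is infinite;
- an internal continuous path of admissible points of ${}^*M_L$, from $a_L$ to $\gamma(\tau_*)$, with $\tau_*$ infinite.

At every point of this path we require:

(a) $y\ge1$, $T=O(y)$, and $\log|F|=O(y)$ for $F\in\mathcal S$;

(b) each quotient of two members of $\mathcal S$ that is infinite at $p_L$ is infinite.

The level $L=1$ is tame: $a_1$ is the standard part of $p_1$, and the arc and the path are constant.

**Lemma IIIA1.** *Let $L$ be tame. Let $\mathcal W$ be a standard open set on which $f$ is analytic, such that ${}^*\mathcal W$ contains all admissible points. There is a component $M^0$ of $M_L\cap\mathcal W$ with $a_L\in{}^*M^0$. Every $F\in\mathfrak q_L$ that is analytic on $\mathcal W$ vanishes on $M^0$. In particular, $\mathfrak q_L$ vanishes along the paths above.*

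**Proof.** Take the component containing the end of $\gamma$. The path lies in ${}^*M^0$. By (10), $F$ and all its derivatives along $M_L$ vanish on $\gamma$ near infinity. By analyticity they vanish on a common half-line. So $F$ vanishes on $M^0$. ∎

### B. Passage to the next level.

**Proposition IIIB1.** *Let $L$ be tame. Suppose that $\Lambda_L$ omits some linear form, or that $a_L^\flat\neq p_L^\flat$. Then there is a tame level $u\gg L$ such that $(\dim\Lambda_u,d_u)$ is lexicographically larger than $(\dim\Lambda_L,d_L)$.*

The proof occupies this part.

**§1. Expansions.** Put $U=-\log|p_L^\flat-a_L^\flat|$, possibly $+\infty$. Then $U\gg L$. There are two cases.

*Case 1: some $\ell\notin\Lambda_L$ has $\ell(T)=O(U)$.* Take such an $\ell$ of least order of magnitude, with $\ell(T)>0$, and put $u=\ell(T)$. Then $\Lambda_u=\Lambda_L\oplus\mathbb R\ell$.

*Case 2: there is no such $\ell$.* Put $u=U$. Then $\Lambda_u=\Lambda_L$.

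By Lemma IIIA1, the fraction field $\mathbf k_0$ of $R_L(a_L)$ lies in $\mathcal O_L$. The numbers of size at most $e^{o(u)}$ form a convex valuation ring containing $\mathbf k_0$ and $u$. If the residue of $u$ is algebraic over $\mathbf k_0$, lift it by Hensel's lemma to a number $u^0$ algebraic over $\mathbf k_0$. Otherwise put $u^0=u$.

Let $\mathbf k\subset{}^*\mathbb R$ be the real closure of $\mathbf k_0(u^0)$, and put $t=e^{-u^0}$. The nonzero elements of $\mathbf k$ have size $t^{o(1)}$. Let $x^0$ be the point of the chart of $R_u$ that extends $a_L^\flat$ and whose other coordinates equal $u^0$. For some standard $\epsilon\in(0,1/2)$,
$$|p_u-x^0|\le t^{2\epsilon}.$$

We consider rings $\mathcal R\subset\mathbf k$ that are finitely generated over $R_L(a_L)$. We assume that $\mathcal R$ contains $u^0$, $1/y$, and the inverses of those $\lambda(\alpha)-\lambda(0)$ that are nonzero at $a_L$.

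A **specialization** is a homomorphism $\mathcal R\to{}^*\mathbb R$ with three properties:

- on $R_L$ it is evaluation at an admissible point;
- it sends $u^0$ to a positive infinite number $u'$;
- all its values have size at most $e^{o(u')}$.

It acts on $x^0$, and on $\mathcal R[t^{\mathbb R}]$ by $t\mapsto e^{-u'}$. The inclusion is a specialization.

**Lemma IIIB1.** *For $F\in R_u$ and $N\in\mathbb N$, there is a polynomial $F_N(\delta)$ over $\mathcal R[t^{\mathbb R}]$ such that, under every specialization,*
$$|F(x^0+\delta)-F_N(\delta)|\le t^N\qquad\text{for }|\delta|\le t^\epsilon .$$

**Proof.** By (2) and Taylor's formula, it suffices to approximate the values of the generators at $x^0$. Generators of $R_L^\flat$ have values in $\mathcal R$. An exponential of a linear form is a power of $t$ times an element of $\mathcal R$. For a new parabolic block, use its asymptotic series.

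For a new hyperbolic block, the difference of the two sides of (9) at $x^0$ lies in $\mathbf k$ and is $O(t^\epsilon)$. So it is zero. Expand the compensators of Definition IA1(b) by partial fractions. They become combinations of the exponentials $e^{-(i\ell+j\ell')(T)}$, with coefficients polynomial in $\ell(T)$. The denominators are nonzero differences of nodes. Each is a unit of $\mathbb R\{\alpha\}$ or an integer multiple of $\lambda(\alpha)-\lambda(0)$, so it is invertible in $\mathcal R$. ∎

**§2. Moving the coefficients.** A path of specializations is called internal and continuous if the evaluation point and the images of the finitely many generators are so.

**Lemma IIIB2.** *Given finitely many infinite elements of $\mathcal R$, there is an internal continuous path of specializations, starting at the inclusion, along which they stay infinite. Its end is a homomorphism into the field of a quasi-regular arc, followed by evaluation at an infinite $\tau_*$. This homomorphism sends $u^0$ to a germ $\gg u_m$.*

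**Proof.** Add $u^0/y$ to the given elements. Let $\bar{\mathbf k}_0$ be the real closure of $\mathbf k_0$.

*Suppose first that $\mathcal R\subset\bar{\mathbf k}_0$.* For each given $g$, choose a positive infinite $g_0\in\mathbf k_0$ and an integer $e$ with $g^{2e}>g_0$. Adjoin $g_0$ and $1/(g^{2e}-g_0)$ to $\mathcal R$. By the primitive element theorem, $\mathcal R\subset R_L(a_L)[1/F,\theta]$ for some $F\notin\mathfrak q_L$. We may assume that the minimal polynomial of $\theta$ is monic over $R_L(a_L)[1/F]$, with invertible discriminant.

Apply tameness with $\mathcal S$ containing $F$ and the numerators and denominators of the $g_0$. Follow the simple real root $\theta$ along the path. Since $\mathfrak q_L$ vanishes there, we obtain homomorphisms, with values of size at most $e^{O(y)}$. Invertible elements keep their signs, so the given elements stay infinite. At the end of the path, use Lemma IIC1.

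*Now suppose that $u^0$ is transcendental over $\mathbf k_0$.* The generators of $\mathcal R$ are the values at $u^0$ of Nash functions over $\bar{\mathbf k}_0$ on an open interval $I\ni u^0$. Evaluation at any $u'\in I$ is a homomorphism. If $L$ is finite, then $\mathbf k_0=\mathbb R$. In that case take the algebraic arc $u'=e^\tau$ and the constant path.

Let $L$ be infinite. Let $w(u')$ be the least absolute value of the given elements, and shrink $I$ so that $w$ is monotone. Its supremum is $+\infty$ or an infinite element of $\bar{\mathbf k}_0$. So there is $u^1\in I\cap\bar{\mathbf k}_0$ with $w(u^1)$ infinite. Move $u'$ from $u^0$ to $u^1$. Then $w$ stays infinite, and in particular $u'\gg L$.

To check sizes, put $\Delta(u')=\min(1,\operatorname{dist}(u',\partial I))$. A Nash function on $I$ is bounded by a constant from $\bar{\mathbf k}_0$ times a power of $u'/\Delta(u')$. Along the segment, either $\Delta(u')\ge\Delta(u^1)\ge e^{-O(L)}$, or $|u'-u^0|\le1$ and $\Delta(u')\ge\Delta(u^0)$. In both cases $\Delta(u')\ge e^{-o(u')}$. So these homomorphisms are specializations. From $u^1$, continue as in the first case. ∎

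**§3. Moving the point.** From now on $(f,J)$ is the system of level $u$. Let $\mathcal S\subset R_u\setminus\mathfrak q_u$ be finite, with $J\in\mathcal S$. Choose $C$ with $|F(p_u)|\ge t^{C-1}$ for $F\in\mathcal S$. Then take $N$ large in terms of $f$, $\mathcal S$ and $C$. It should be large enough for Lemmas IB1 and IIC2 to apply below, and for corrections to change members of $\mathcal S$ only by factors $1+o(1)$.

Let $\mathbf F$ be the real closure of $\mathbf k(t^{\mathbb R})$ in ${}^*\mathbb R$. The set
$$Y=\{\delta:\ |\delta|\le t^{2\epsilon},\ \ |f_N(\delta)|\le Ct^N,\ \ |F_N(\delta)|\ge t^C\text{ for }F\in\mathcal S\}$$
is closed, bounded and semialgebraic over $\mathbf F$. In Case 2 we add the conditions
$$t/2\le|\delta^\flat|\le2t,\qquad \delta^\flat\text{ vanishes in the free coordinates of level }L.\tag{11}$$
In both cases $Y$ contains $\delta^0=p_u-x^0$.

Let $w$ be the minimum of the functions $|F_N/F'_N|$, over the quotients $F/F'$ that are infinite at $p_u$. If there are none, let $w=1$. Maximize $w$ on the semialgebraic component of $Y\cap\{w\ge w(\delta^0)\}$ containing $\delta^0$. The maximum $w_1$ is a local maximum value of $w$ on $Y$. There are finitely many such values, so $w_1\in\mathbf F$. Every component of $Y\cap\{w=w_1\}$ therefore contains a point over $\mathbf F$ (see [BCR] for these facts). Thus $\delta^0$ is joined to a point over $\mathbf F$ by a semialgebraic path in $Y$ on which $w\ge w(\delta^0)$.

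The field $\mathbb K=\mathcal O_u/\mathfrak m_u$ is complete for its $t$-adic valuation, by countable saturation. The closure of $\mathbf k[t^{\mathbb R}]$ in $\mathbb K$ is the field of series over $\mathbf k$ with exponents tending to infinity. This field is real closed, so it contains $\mathbf F$. We may therefore extend the path, by a segment shorter than any prescribed power of $t$, to a point $\tilde\delta$ with coordinates in $\mathbf k[t^{\mathbb R}]$.

Correct each point $x^0+\delta$ of this path. We obtain an internal continuous path in ${}^*M_u$ that starts at $a_u$ and satisfies (a) and (b) of Definition IIIA1.

**Lemma IIIB3.** *Along this path, the values of $\mathfrak q_u$ lie in $\mathfrak m_u$.*

**Proof.** By (2), Taylor expansion at $x^0$ maps $R_u$ to the Tate algebra $\mathbb K\langle\delta/t^\epsilon\rangle$. Each point of the path defines a continuous homomorphism to $\mathbb K$ from the affinoid algebra
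$$\mathcal B=\mathbb K\langle\delta/t^\epsilon,\ t^{C+1}/J\rangle/(f).$$
Affinoid algebras are noetherian, and the residue fields of their maximal ideals are finite over $\mathbb K$ [BGR]. Since $J$ is invertible, each completed local ring of $\mathcal B$ is a power series ring in the free coordinates.

By (10), the ideal $I=\mathfrak q_u\mathcal B$ is stable under the derivatives in these coordinates. So at each maximal ideal it is zero or the unit ideal. Hence $I=I^2$, and $I$ is generated by an idempotent $e$.

Approximate $e$ within $t$ by a polynomial in $\delta$ and $1/J$. Along the path this gives an internal continuous function whose values are all infinitely close to $0$ or $1$. It starts near $0$, so it stays near $0$. Thus $e$ vanishes at every point of the path. ∎

**§4. The level $u$ is tame.** Enlarge $\mathcal R$ by the coefficients of $\tilde\delta$, and by the inverses of the leading coefficients of $F_N(\tilde\delta)$ for $F\in\mathcal S$. Apply Lemma IIIB2 to the infinite quotients of these leading coefficients. Under every specialization, the point $\tilde x=x^0+\tilde\delta$ is admissible and satisfies
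$$|f(\tilde x)|\le t^{N-1},\qquad |F(\tilde x)|\ge t^{C+1}\quad(F\in\mathcal S).$$
Its correction $x$ continues the path of §3 in ${}^*M_u$. Condition (a) is clear. Condition (b) holds because an infinite quotient has either a negative leading exponent, or exponent zero and an infinite leading coefficient.

At the end, $\tilde x$ is the value at $\tau_*$ of a germ with coordinates in $K[t^{\mathbb R}]$. Evaluation at any infinite $\tau$ is a specialization, so our estimates hold for this germ. Lemma IIIB1 gives the approximation hypothesis of Lemma IIC2. For analytic coefficients that involve both charts, use Taylor's formula in the new $\alpha$. Hence the path ends on a quasi-regular arc, and $y$ is equivalent to the top element of its scale.

Let $F\in\mathfrak q_u$ and $N'\in\mathbb N$. The leading coefficient of $J(\tilde x)$ is invertible in $\mathcal R$. So Lemma IIIB1 and the iteration in Lemma IB1 give $P\in\mathcal R[t^{\mathbb R}]$ with $|F(x)-P|\le t^{N'}$ under every specialization. Under the inclusion, $F(x)\in\mathfrak m_u$ by Lemma IIIB3. Hence $P$ has no exponent below $N'$.

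It follows that $F$ is flat on the new arc. By Theorem IIB1 it vanishes there. So $u$ is tame.

**§5. The dimension increases.** In Case 1 the proposition is proved. In Case 2, take the inclusion and write $x^\flat=a_L^\flat+\hat\delta$ in $\mathbb K$, where $\hat\delta$ is a series over $\mathbf k$. By (11),
$$\hat\delta=\delta_1t+\text{higher terms},$$
where $\delta_1\ne0$ vanishes in the free coordinates of level $L$.

The Taylor series at $a_L^\flat$ of the system $f^\flat$ of level $u$ vanishes at $\hat\delta$, and its Jacobian matrix has full rank there. The $d_L$ derivations of $R_L^\flat(a^\flat_L)$ with respect to the free coordinates extend to $\mathbf k$. Let them act on series coefficientwise, and apply them and $d/dt$ to this identity. We get $d_L+1$ vectors in the kernel of the Jacobian matrix. Their leading terms $D_ia_L^\flat$ and $\delta_1$ are linearly independent. Hence $d_u\ge d_L+1$, which proves Proposition IIIB1. ∎

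### C. Main theorem 2.

A **term** is a function composed of polynomials, $1/x$, $\exp$, and derivatives of basic functions. It is considered on the open set where denominators are nonzero and all arguments are interior to their domains. We use the following result of Lion [L], which rests on Wilkie's theorem of the complement [W].

*For each $n$, let $\mathfrak F_n$ be an algebra of smooth functions on $\mathbb R^n$ containing the affine functions. Suppose the family is stable under partial derivatives, right composition with affine maps, and inversion of nowhere vanishing functions. If every system of $n$ functions in $\mathfrak F_n$ has finitely many nonsingular zeros, then all these functions are definable in one o-minimal structure.*

**Theorem IIIC1 (main theorem 2).**

*(i) A square system of terms has finitely many nonsingular zeros.*

*(ii) Let $F_1,F_2,\dots$ be polynomials in the partial derivatives of finitely many terms. Their common zero set is that of finitely many of them.*

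*(iii) The structure $\mathbb R_{\rm Dul}$ is o-minimal.*

**Proof.** Name all subterms by new variables, and add their defining equations. This preserves nonsingularity. All functions are now polynomials in the variables, their exponentials, and the derivatives of finitely many basic functions applied to variables.

If (i) fails, take a sequence $p_i$ of distinct nonsingular zeros. If (ii) fails, take points $p_i$ at which $F_1,\dots,F_i$ vanish but some $F_j$ does not. Let $p$ be the class of the sequence. Every one of the given functions vanishes at $p$.

Treat the infinite coordinates of $p$ as coordinates $T$, and the finite ones, after translation, as coordinates $\alpha$. A basic function with an infinite argument becomes a block. The others become analytic germs in $\alpha$. For each hyperbolic block, add a coordinate $T$ and the equation (9) defining it. Then $p$ is admissible and linked.

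Start from $L=1$ and apply Proposition IIIB1 repeatedly. The pair $(\dim\Lambda_L,d_L)$ is bounded, so we reach a tame level with $a_L^\flat=p$. By Lemma IIIA1, infinitely many $p_i$ lie in the projection of $M^0$. This is a connected set on which all the given functions vanish. In case (i) it contains an isolated zero, so it is a single point. In case (ii) it contradicts the choice of the $p_i$. This proves (i) and (ii).

For (iii), apply Lion's theorem to the everywhere defined terms. Composing a basic function with the maps $T_0+e^x$ and $a+(b-a)/(1+e^x)$ gives such a term. The basic function is definable from that term and $\exp$. ∎

## IV. Proof of Theorem 0 and its corollaries.

**§1. Theorem 0.** Part (i) follows from Theorem IIIC1 and Propositions VA1 and VB1 below.

For (ii), write the field locally as $gY$, where $Y$ has isolated complex singularities and $g$ is meromorphic. Poles occur only on the line at infinity. We use the classical reduction of singularities ([IY2], §§8 and 24). After finitely many blow-ups, the singularities of the foliation are elementary. The zeros and poles of $g$, together with the exceptional curves, form a divisor with normal crossings. Each of its components is invariant or everywhere transverse to the foliation.

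The polycycle or monodromic point becomes a closed leaf, or a polycycle whose corners are hyperbolic sectors of saddles and semi-hyperbolic points. It meets no transverse component, because the neighbouring orbits avoid the divisor.

Along a regular arc, the transition map is analytic and the time is meromorphic. At a corner, $g$ is a unit times a monomial in equations of separatrices, so the appendix applies. The return map is a composition of these transitions and their inverses. The return time is the sum of the corresponding times. Both are definable. ∎

**§2. Corollary 2.** Suppose there are infinitely many limit cycles, or infinitely many critical orbits in an annulus with nonconstant period. By the Poincaré–Bendixson reduction ([IY2], §24), a subsequence accumulates on a closed leaf, a monodromic point or a monodromic polycycle of the foliation.

By §1, the return map and the return time are definable on a half-transversal there. So are the set of isolated fixed points of the former and the set of isolated critical points of the latter. A discrete definable set is finite, which is a contradiction. ∎

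**§3. Corollary 1.** Use the coordinates of the appendix near each vertex. No vertex splits. So, uniformly in $\nu$, an orbit passing close to a vertex either tends to it in one direction of time or crosses one of its hyperbolic sectors.

For small $U$ and $\nu$, a closed orbit in $U$ therefore consists of such crossings, joined by regular arcs along the edges of $\Gamma$. By the Jordan curve theorem it meets each transversal segment at most once. So there are finitely many itineraries.

Fix an itinerary with $n$ crossings. Parametrize the $j$th crossing by the variable $T_j$ of the appendix. Its entry and exit coordinates are terms in $(T_j,\nu)$ with nonzero derivative in $T_j$. Matching each exit with the next entry, through an analytic regular transition, gives equations $g_1=\dots=g_n=0$, where the $g_j$ are terms. Limit cycles correspond to solutions that are isolated for fixed $\nu$. These form a definable family of finite sets, so their number is bounded.

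For the multiplicities we use a derivation as in [M]. The equations $g_1=\dots=g_{n-1}=0$ define a smooth curve. The maximal minors of their Jacobian matrix in $T$ form a nonvanishing tangent field $\mathcal X$. By Theorem IIIC1(ii), there is $N$ such that, on this curve, the vanishing of $\mathcal X^ig_n$ for $i\le N$ implies its vanishing for all $i$. So a cycle of multiplicity greater than $N$ is not isolated. ∎

## Appendix V.

In both parts we allow the field to be multiplied by a unit and by a monomial, with integer exponents, in equations of analytic separatrices. This affects only the time.

### A. Hyperbolic saddles.

**Proposition VA1.** *In an analytic unfolding of a hyperbolic saddle, the transition map and the transition time are terms in $(T,\alpha)$, where $e^{-T}$ is the entry coordinate.*

**Proof.** The usual preparation, analytic in $\alpha$, brings the foliation to the form
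$$\dot x=x,\qquad \dot y=-\lambda y+xy^2B(x,y,\alpha).$$
After rescaling, $B$ is holomorphic and bounded for $|x|,|y|<4$. The orbit from $(e^{-T},1)$ is $x=X$, $y=Yw$, where $X=e^{s-T}$, $Y=e^{-\lambda s}$ and
$$\frac{dw}{ds}=XYw^2B(X,Yw,\alpha),\qquad w(0)=1.\tag{12}$$
The exit coordinate is $e^{-\lambda T}w(T)$. The time element is $x^{-a}y^{-b}V(x,y,\alpha)\,ds$, with $a,b\in\mathbb N$ and $V$ holomorphic. So the time is $e^{(a+b\lambda)T}\Phi$, where
$$\Phi=\int_0^Te^{-as-b\lambda(T-s)}w^{-b}V(X,Yw,\alpha)\,ds.$$
We show that $w(T)$ and $\Phi$ are hyperbolic germs. The argument applies at each nearby real value of $\alpha$.

On the complex segment $[0,T]$ we have $|X|,|Y|\le1$ and $|XY|\le\Delta=\max(|e^{-T}|,|e^{-\lambda T}|)$. So $w=1+O(|T|\Delta)$, which gives Definition IA1(a).

Multiply the right side of (12) by $\varepsilon$. The solution is holomorphic and close to $1$ for $|\varepsilon|\le c/(|T|\Delta)$. So up to $O(e^{-NT})$ we may replace $w(T)$ and $\Phi$ by Taylor polynomials in $\varepsilon$, evaluated at $\varepsilon=1$.

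Their coefficients are finite sums of integrals over simplices $0<s_1<\dots<s_m<T$. The integrands are products of holomorphic functions of $(X(s_l),Y(s_l))$ and, for $\Phi$, the exponential above. Expanding these functions gives a series $\sum c_\beta(\alpha)E_\beta$ of compensators, with $\sum\sup|c_\beta|<\infty$. For $m\geq1$, a compensator is
$$\frac1{2\pi i}\int_{\operatorname{Re}\zeta=-1}\frac{e^{-\zeta T}\,d\zeta}{(\zeta_0-\zeta)\cdots(\zeta_m-\zeta)} .$$

Take $N\notin\mathbb N+\lambda(0)\mathbb N$. For small $\alpha$, all nodes stay at a positive distance from the line $\operatorname{Re}\zeta=N$. Shift the contour to that line. The new integral is $O(e^{-NT})$, uniformly in the nodes.

Group the residue terms according to the list of nodes crossed; there are finitely many such lists. Each group is a divided difference of $e^{-\zeta T}A(\zeta,\alpha)$, with $A$ holomorphic for $\operatorname{Re}\zeta<N$. By Leibniz's rule, it is an $\mathbb R\{\alpha\}$-linear combination of compensators. This gives Definition IA1(b). ∎

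### B. Semi-hyperbolic points.

The use of the holonomy of the strong separatrix follows Martinet and Ramis [MR].

**Proposition VB1.** *In a non-splitting unfolding of a semi-hyperbolic point, the transition map and the transition time through a hyperbolic sector are terms in $(T,\alpha)$. Here $e^{-T}$ is a suitable analytic coordinate on a transversal to the strong separatrix.*

**Proof.** *Preparation.* Let the multiplicity be $k+1$. Straighten the strong separatrix, so that the field is $xA\,\partial_x+B\,\partial_y$ with $B_y\ne0$. Suppose $A=x^jA_j(y,\alpha)+O(x^{j+1})$ with $j<k$. Constancy of the multiplicity gives $A_j(0,\alpha)=0$. So the change $x\mapsto x\exp(x^jg(y,\alpha))$, with $B|_{x=0}\,\partial_yg=-A_j$, removes $A_j$.

After finitely many steps, a rescaling and possibly a reversal of time, the foliation on the hyperbolic side $x>0$ becomes
$$\frac{dy}{dz}=y+O(|x|+|y|^2),\qquad z=x^{-k}.$$
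If the monomial factor involves a weak separatrix, we take that separatrix to be $y=0$.

*Holonomy.* Fix a small $y_0>0$ and then a large $z_0$. For $|\arg z|<\pi/4$ with $|z|$ large, integrate along the segment from $z$ to $z_0$. The disc $|y|<2y_0$ is mapped into itself. So the exit coordinate is a bounded holomorphic first integral on the product of this sector and the disc. The time is holomorphic there for $y\neq0$. Let $d(x)$ and $\mathcal T(x)$ be their restrictions to $y=y_0$. Then $\mathcal T=O(e^{C|z|})$. The section $y=-y_0$ is treated in the same way.

Let $h$ be the holonomy along the circle $|y|=y_0$. It is analytic in $(x,\alpha)$, with $z\circ h=z+2\pi i+O(x)$ and $\bar h=h^{-1}$. For $x$ in a smaller sector, the lifted circle stays in the product above. Hence
$$d\circ h=d,\qquad \mathcal T\circ h-\mathcal T=P,$$
where $P$, which is minus the time along the lift, is meromorphic in $x$.

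*Sectorial solutions.* Consider the equations
$$Z\circ h-Z=2\pi i,\qquad \Theta\circ h-\Theta=P .$$
Each has a unique formal solution consisting of a multiple of $\log x$ and a Laurent series without constant term. The coefficients are analytic in $\alpha$, and real by symmetry. After a real analytic change of $x$ on the section, and with $x=e^{-T}$,
$$\hat Z=z+\mu T-\hat G_0,\qquad \hat\Theta=Q(1/x,\alpha)+\mu_1T+\hat G_1 .$$
Here $Q$ is polynomial in $1/x$, and $\hat G_0,\hat G_1$ are power series.

On each sector $|\arg z-\pi/2-j\pi|<7\pi/8$ there are unique holomorphic solutions with these expansions, uniformly in $\alpha$. This is the classical construction of Fatou coordinates ([IY2], §21). If a truncation $\Theta_N$ leaves the remainder $r=P-(\Theta_N\circ h-\Theta_N)$, the solution is $\Theta_N-\sum_{n\ge0}r\circ h^n$ for even $j$, and $\Theta_N+\sum_{n\ge1}r\circ h^{-n}$ for odd $j$. The same formulas give $Z$.

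Let $G^+$ and $G^-$ be the pairs $(G_0,G_1)$ for $j=0$ and $j=-1$. They are conjugate. On the overlap of two consecutive sectors, an $h$-invariant holomorphic function is $2\pi i$-periodic in $Z$. So it is a holomorphic function, on a punctured disc, of whichever of $e^{\pm Z}$ is small.

Differences of consecutive solutions are invariant and tend to zero. Hence they are $O(e^{-c|z|})$ on the overlaps. Moreover $G^-=\phi\cdot G^+$ for some $\phi\in\mathcal G$, since $e^{-Z^+}=H[G^+]$. The relation $G^+=\phi^{-1}\cdot G^-$ continues $G^+$ to the whole of $\Pi$. Gluing the sectorial solutions by a partition of unity in $\arg x$, chosen to keep $G^+$ on $\Sigma$, gives $G^\sharp$. So $G^+$ is a lateral germ. Let $G=\psi\cdot G^+$ be the associated parabolic germ.

*Conclusion.* The function $d$ is invariant and bounded, so it is holomorphic in $(H[G^+],\alpha)$ at $H=0$. The function $\mathcal T-\Theta^+$ is invariant and $O(|H|^{-C})$, so it is meromorphic there. Changing coordinates by $\psi$, we obtain
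$$d=d_1(H[G],\alpha),\qquad \mathcal T=Q(e^T,\alpha)+\mu_1T+G_1+H[G]^{-n}d_2(H[G],\alpha),$$
with $n\in\mathbb N$ and $d_1,d_2$ analytic. They are real because $d$, $\mathcal T$ and $G$ are. These formulas are terms. ∎
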